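\documentclass[a4paper,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Lep}{\mathscr{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hor}{\mathrm{Hor}}
\newcommand{\Ver}{\mathrm{Ver}}

\title{The strong topological Rokhlin property and amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct amenable groups which have the strong topological Rokhlin property and are not virtually cyclic. They can be chosen solvable of derived length three, or of intermediate growth. In the opposite direction, we prove that a finitely presented elementary amenable group, or a finitely generated metabelian group, has this property exactly when it is virtually cyclic.
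\end{abstract}
\maketitle

\section{Introduction}
The continuous actions of a countable group on the Cantor space form a Polish space, which is partitioned into conjugacy classes. The group has the strong topological Rokhlin property (STRP) if one of these classes is comeager. For such a group, every question about generic Cantor actions is a question about a single action.

We study which amenable groups have the STRP. The property holds for $\Z$ by Kechris and Rosendal \cite{KR}, for free groups of finite rank by Kwiatkowska \cite{Kw}, and for free products of finitely many finite or cyclic groups by Doucha \cite{Do}. The amenable groups on this list are virtually cyclic. The property fails for $\Z^d$ with $d\geq2$ by Hochman \cite{Ho}, for finitely generated nilpotent groups which are not virtually cyclic \cite{Do}, and for amenable groups which are not finitely generated \cite{DMT}. Carrasco-Vargas \cite{CV} showed that it fails for each recursively presented group carrying a subshift of finite type (SFT) of nonzero Medvedev degree. This covers further amenable groups, such as the lamplighter group and the first Grigorchuk group.

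These results suggest that an amenable group with the STRP should be virtually cyclic. Our first theorem shows that this is false.

\begin{theorem}\label{main}
Each of the following classes contains continuum many pairwise non-isomorphic groups which have the STRP and are not virtually cyclic:
\begin{enumerate}
\item two-generated torsion-free solvable groups of derived length three;
\item finitely generated groups of intermediate growth.
\end{enumerate}
\end{theorem}

The groups in (1) are central extensions of $\Z\wr\Z$, taken from a family introduced by P.~Hall in 1954 \cite{Hall}. Our second theorem shows that the expected answer is correct in three large classes.

\begin{theorem}\label{classification}
Let $G$ be a finitely generated group satisfying one of the following conditions:
\begin{enumerate}
\item $G$ is finitely presented and elementary amenable;
\item $G$ is recursively presented, torsion-free and solvable;
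\item $G$ is metabelian.
\end{enumerate}
Then $G$ has the STRP if and only if it is virtually cyclic.
\end{theorem}

In particular, the derived length in Theorem \ref{main} is optimal, and the problem is settled for finitely presented solvable groups. The method behind Theorem \ref{classification} also gives an obstruction which does not involve amenability. Recall that a subgroup $B\leq K$ is commensurated if $B\cap gBg^{-1}$ has finite index in $B$ for all $g\in K$. Normal subgroups are examples.

\begin{theorem}\label{commensurated}
Let $K$ be a finitely generated group with an infinite, finitely generated, commensurated subgroup of infinite index. Then no recursively presented group containing $K$ has the STRP.
\end{theorem}

This contains the examples of \cite{CV} coming from Baumslag--Solitar groups, branch groups and direct products. It applies to every recursively presented extension whose kernel and quotient are infinite and finitely generated.

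All three proofs use Doucha's symbolic characterization of the STRP (Theorem \ref{doucha}). For Theorem \ref{main} we start with a group whose center has infinite rank, and add central relations in stages. Each stage either rules out a basic open set of subshifts, or writes the language of one of its members into the relations. A simulation result, built on \cite{AS,DRS,BSa}, lets an SFT read this language back.

For Theorems \ref{classification} and \ref{commensurated} we observe that the argument of \cite{CV} only needs one cylinder of an SFT to have no computable points. Our main construction of such cylinders stores a real number as the slope of a function on a subgroup, and reads its digits at two different speeds. It does not require a grid to be embedded in the group.

\section{Preliminaries}
We write $\N=\{0,1,\dots\}$.

\subsection{Groups and subshifts}
Let $G$ be a group with a finite symmetric generating set $S$. A word $w\in S^*$ represents an element $\underline w\in G$, and $\varepsilon$ is the empty word. By a recursively presented group we mean a finitely generated group in which $\{w:\underline w=1_G\}$ is recursively enumerable.

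For a finite alphabet $\A$, the group acts on $\A^G$ by $(gx)(h)=x(g^{-1}h)$. Subshifts are the nonempty closed invariant subsets, and morphisms are the continuous equivariant maps. A pattern presentation is a map $p$ from a finite subset of $S^*$ to $\A$. It appears in $x$ at $g$ if $x(g\underline w)=p(w)$ for all $w$ in its domain. An SFT is a subshift obtained by forbidding finitely many pattern presentations, and a sofic subshift is the image of an SFT under a morphism.

We denote by $\Lep(X)$ the set of pattern presentations which appear in some element of $X$. We denote by $\Lep_k(X)$ the set of those whose domain is the set $W_k$ of words of length at most $k$.

\subsection{The space of subshifts}
The set $S(\A^G)$ of subshifts of $\A^G$ carries the topology with basic open sets $\{Y:\Lep_k(Y)=\Lep_k(X)\}$. Following \cite{Do}, a subshift $X$ is \emph{projectively isolated} if there are a morphism $\phi\colon\B^G\to\A^G$ and a nonempty open subset of $S(\B^G)$ all of whose elements have image $X$ under $\phi$.

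\begin{theorem}[{\cite[Theorem A]{Do}}]\label{doucha}
The group $G$ has the STRP if and only if, for every finite $\A$, the projectively isolated subshifts are dense in $S(\A^G)$.
\end{theorem}

Call $X$ \emph{$k$-minimal} if no proper subshift $Y\subset X$ satisfies $\Lep_k(Y)=\Lep_k(X)$. This notion is also taken from \cite{Do}.

\begin{lemma}\label{isolation}
Every subshift $Z$ contains a $k$-minimal subshift $X$ with $\Lep_k(X)=\Lep_k(Z)$. A sofic $k$-minimal subshift is projectively isolated.
\end{lemma}
\begin{proof}
The first assertion follows from compactness and Zorn's lemma. For the second, write $X=\phi(Y)$ with $Y\subset\B^G$ an SFT. By the Curtis--Hedlund--Lyndon theorem, $\phi$ is given by a local rule and extends to $\B^G$. If $m$ is large, every subshift $Y'$ with $\Lep_m(Y')=\Lep_m(Y)$ satisfies $Y'\subset Y$ and $\Lep_k(\phi(Y'))=\Lep_k(X)$. Hence $\phi(Y')=X$.
\end{proof}

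\subsection{Computability}
A configuration $x\in\A^G$ is computable if the function $w\mapsto x(\underline w)$ is computable. A subset of $\A^\N$ or $\A^\Z$ is effectively closed if its complement is a recursively enumerable union of cylinders. This notion extends to finite products of such spaces, and by compactness it is preserved by coordinate projections. We use three known results.

\begin{theorem}[{\cite[Proposition 3.1]{CV}}]\label{decidable}
If $G$ is recursively presented and $X$ is projectively isolated, then $\Lep(X)$ is decidable.
\end{theorem}

\begin{theorem}[\cite{AS,DRS}]\label{rows}
Let $\mathcal T$ be an effectively closed subshift on $\Z$. The configurations on $\Z^2$ whose rows are all equal and belong to $\mathcal T$ form a sofic subshift.
\end{theorem}

\begin{theorem}[\cite{Hanf}]\label{hanf}
There are a finite set $\Theta$, an element $\theta_0\in\Theta$ and relations $\Hor,\Ver\subset\Theta^2$ such that the set of maps $\tau\colon\N^2\to\Theta$ satisfying
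\[\tau(0,0)=\theta_0,\qquad(\tau(i,j),\tau(i+1,j))\in\Hor,\qquad(\tau(i,j),\tau(i,j+1))\in\Ver\]
for all $i,j$ is nonempty and has no computable element.
\end{theorem}

We fix these data and call such maps \emph{tilings}. Hanf's theorem is stated for the plane with a prescribed tile at the origin. The version above follows by folding the plane along both axes and propagating a mark from the origin along each boundary ray.

\section{Proof of Theorem \ref{main}}
We first show that an SFT can read information stored in the relations of a group which has a central copy of $\Z^2$. The Toeplitz coding in the proof is the one used by Barbieri and Sablik for semidirect products \cite{BSa}, see also \cite{Ba}. Our extensions need not split, and for this reason we let the layers of the coding have unrelated phases. Testing a relation with a proper coloring is a device known from the domino problem, see \cite{ABJ}.

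\begin{proposition}\label{simulation}
Let $G$ be a finitely generated group and let $H\cong\Z^2$ be a central subgroup. Let $(p_n,w_n)_{n\in\N}$ be a computable sequence, where $p_n$ is a pattern presentation over $\A$ and $w_n\in S^*$. Let $X$ be the set of $x\in\A^G$ such that $x$ is fixed by $H$, and $p_n$ does not appear in $x$ whenever $\underline{w_n}\in H$. If $X$ is nonempty, then it is sofic.
\end{proposition}
\begin{proof}
\emph{Step 1: a description of $X$ which does not refer to the word problem.}
Choose a finite set $\Lambda\supset\A$ with at least three elements, and let $I=S^*\times(\{*\}\cup\N)$. Let $E$ be the set of $\eta\in\Lambda^I$ such that $\eta(\varepsilon,*)\in\A$ and, for every $n$,
\[\bigl(\eta(w,*)=p_n(w)\text{ for all $w$ in the domain of $p_n$}\bigr)\ \Longrightarrow\ \eta(\varepsilon,n)\neq\eta(w_n,n).\]
We identify $I$ computably with $\N$. Then $E$ is effectively closed. For $s\in S\cup\{\varepsilon\}$ put $(\sigma_s\eta)(w,i)=\eta(sw,i)$. Call a family $(\eta_g)_{g\in G}$ of elements of $E$ \emph{coherent} if
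\[\eta_{gs}=\sigma_s\eta_g\quad\text{and}\quad\eta_{gh}=\eta_g\qquad(g\in G,\ s\in S,\ h\in H).\]
Such a family satisfies $\eta_g(w,i)=\eta_{g\underline w}(\varepsilon,i)$. We claim that $X$ is the set of configurations $x(g)=\eta_g(\varepsilon,*)$ obtained from coherent families.

A configuration of this form is fixed by $H$. If $p_n$ appears in it at $g$, then $\eta_g(\varepsilon,n)\neq\eta_{g\underline{w_n}}(\varepsilon,n)$, so $\underline{w_n}\notin H$. Thus it belongs to $X$.

Conversely, let $x\in X$. If $\underline{w_n}\notin H$, the graph on $G/H$ joining $gH$ to $g\underline{w_n}H$ has no loops and has degree at most two, so it has a proper coloring $\kappa_n\colon G/H\to\Lambda$. If $\underline{w_n}\in H$, let $\kappa_n$ be constant. The formulas $\eta_g(w,*)=x(g\underline w)$ and $\eta_g(w,n)=\kappa_n(g\underline wH)$ define a coherent family. This proves the claim.

\emph{Step 2: coding by sequences.}
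Let $\$$ be a new symbol. A sequence $y\in(\Lambda\cup\{\$\})^\Z$ is a \emph{code} of $\eta\in\Lambda^\N$ if there is a $3$-adic integer $r$ such that, for all $j\in\Z$ and $n\in\N$,
\[y(j)=\begin{cases}\eta(n)&\text{if }j+r\equiv3^n\pmod{3^{n+1}},\\ \$&\text{if }j+r\equiv2\cdot3^n\pmod{3^{n+1}}.\end{cases}\]
Every $\eta$ has a code, and a shift of a code of $\eta$ is a code of $\eta$. Moreover, a code determines $r$, and hence $\eta$. Indeed, suppose that $r$ is known modulo $3^n$. The integers $j$ with $j+r\equiv0\pmod{3^n}$ form three classes modulo $3^{n+1}$, and $y$ is constantly $\$$ on exactly one of them. This determines $r$ modulo $3^{n+1}$.

Let $\mathcal T$ be the set of tuples $(y_s)_{s\in S\cup\{\varepsilon\}}$ for which there is $\eta\in E$ such that each $y_s$ is a code of $\sigma_s\eta$. The $3$-adic integers $r_s$ of the different layers may be different. The set $\mathcal T$ is nonempty and shift-invariant. It is effectively closed, being a projection of the effectively closed set of all corresponding $((y_s),(r_s),\eta)$. The decoding map $\mathcal T\to E$, which returns $\eta$, is shift-invariant. It has closed graph, so it is continuous.

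\emph{Step 3: the sofic extension.}
Let $a,b$ be a basis of $H$. Let $Y$ be the set of configurations $y=(y_s)_{s\in S\cup\{\varepsilon\}}$ on $G$, over the alphabet of $\mathcal T$, such that for every $g\in G$:
\begin{enumerate}
\item $y(gb)=y(g)$, and the row $(y(ga^j))_{j\in\Z}$ belongs to $\mathcal T$;
\item $y_s(g)=y_\varepsilon(gs)$ for every $s\in S$.
\end{enumerate}
Condition (1) defines a sofic subshift: on each coset of $H$, impose the rules of an SFT cover provided by Theorem \ref{rows}. Condition (2) is local. Hence $Y$ is sofic or empty.

Given $y\in Y$, let $\eta_g\in E$ be decoded from the row at $g$. Then $\eta_{ga}=\eta_{gb}=\eta_g$. Since $a$ is central, $y_s(ga^j)=y_\varepsilon(gsa^j)$ for all $j$. The same sequence is therefore a code of $\sigma_s\eta_g$ and of $\eta_{gs}$, so the family $(\eta_g)$ is coherent.

Conversely, let $(\eta_g)$ be coherent. For each coset of $H$ choose a representative $g$ and a code $c$ of $\eta_g$, and put $y_\varepsilon(ga^jb^k)=c(j)$. Define the other layers by (2). As $a$ and $b$ are central, every layer is invariant under $b$, and for every $g\in G$ the sequence $(y_s(ga^j))_j$ is a code of $\eta_{gs}=\sigma_s\eta_g$. So $y$ belongs to $Y$ and decodes to the given family. By Step 1, the map $y\mapsto(\eta_g(\varepsilon,*))_{g\in G}$ is a morphism from $Y$ onto $X$.
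\end{proof}

The next result supplies the groups. Its proof follows the pattern of the coinfinite extension arguments of recursion theory.

\begin{theorem}\label{central}
Let $\Gamma$ be a finitely generated group. Let $(z_n)_{n\in\N}$ be a computable sequence of words representing a basis of a free abelian central subgroup of $\Gamma$. For $R\subset\N$ put
\[\Gamma_R=\Gamma/\langle\underline{z_n}:n\in R\rangle.\]
Then $\Gamma_R$ has the STRP for continuum many sets $R$.
\end{theorem}
\begin{proof}
We use the same generators for all these groups. We identify configurations on $\Gamma_R$ with configurations on $\Gamma$ fixed by every $\underline{z_n}$ with $n\in R$. This does not change which pattern presentations appear.

List all triples $(\A,k,\mathcal F)$, where $\A$ is a finite subset of $\N$, $k\in\N$, and $\emptyset\neq\mathcal F\subset\A^{W_k}$. We construct partitions
\[\N=R_i\sqcup R_i'\sqcup U_i,\]
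starting with $U_0=\N$. The sets $R_i$ and $R_i'$ increase with $i$. They consist of the integers already placed inside and outside $R$, respectively. Each $U_i$ will be infinite and decidable. The construction itself is not required to be effective.

At stage $i$ we consider the $i$-th triple $(\A,k,\mathcal F)$ and the group $\Gamma_{R_i\cup U_i}$, in which all undecided relations hold.

\emph{Case 1: no subshift $X$ on $\Gamma_{R_i\cup U_i}$ satisfies $\Lep_k(X)=\mathcal F$.}
For $P\subset\N$ let $X_P$ be the set of configurations in $\A^{\Gamma_P}$ in which no element of $\A^{W_k}\smallsetminus\mathcal F$ appears. By assumption, some $p\in\mathcal F$ appears at the identity in no element of $X_{R_i\cup U_i}$. This set is the directed intersection of the compact sets $X_P$ with $P\subset R_i\cup U_i$ finite. So the same is true of one of these $X_P$. We move $P\cap U_i$ into $R_{i+1}$. For any $R\supset R_{i+1}$, no subshift $X$ on $\Gamma_R$ then satisfies $\Lep_k(X)=\mathcal F$.

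\emph{Case 2: there is such a subshift.}
By Lemma \ref{isolation} we can choose one which is $k$-minimal. Call it $X^{(i)}$. Enumerate $U_i$ increasingly as
\[a<b<m_0<m_0'<m_1<m_1'<\cdots,\]
and let $(p_n)$ be a computable enumeration of all pattern presentations over $\A$. We move $a$ and $b$ into $R_{i+1}'$. We move $m_n$ into $R_{i+1}'$ if $p_n\in\Lep(X^{(i)})$, and into $R_{i+1}$ otherwise. The integers $m_n'$ remain undecided, and they form an infinite decidable set.

In either case, we end the stage by moving the least undecided integer into $R_{i+1}$ or $R_{i+1}'$, as we please. Let $R=\bigcup_iR_i$. The binary choices at the ends of the stages produce continuum many different sets $R$.

We now verify that $\Gamma_R$ has the STRP. A nonempty basic open subset of $S(\A^{\Gamma_R})$ has the form $\{X:\Lep_k(X)=\mathcal F\}$. The stage $i$ which treated $(\A,k,\mathcal F)$ must have been in Case 2. Since $R\subset R_i\cup U_i$, the set $X^{(i)}$ is a subshift on $\Gamma_R$, and it lies in the given open set.

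Let $H\leq\Gamma_R$ be generated by the images of $z_a$ and $z_b$, with $a,b$ as in that stage. It is central, and it is isomorphic to $\Z^2$ because $a,b\notin R$. It fixes every element of $X^{(i)}$ because $a,b\in U_i$. By independence of the elements $\underline{z_n}$,
\[z_{m_n}\text{ represents an element of }H\iff m_n\in R\iff p_n\notin\Lep(X^{(i)}).\]
The sequence $(p_n,z_{m_n})$ is computable because $U_i$ is decidable, and the set associated to it in Proposition \ref{simulation} is exactly $X^{(i)}$. Thus $X^{(i)}$ is sofic on $\Gamma_R$, and it is projectively isolated by Lemma \ref{isolation}. We conclude by Theorem \ref{doucha}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Distinct sets $R$ give distinct normal subgroups of $\Gamma$, and there are only countably many homomorphisms from $\Gamma$ to a given countable group. So Theorem \ref{central} always yields continuum many isomorphism types. It remains to choose $\Gamma$.

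Let $M$ be the free abelian group with basis $(e_n)_{n\in\N}$. Suppose that a group $Q$ acts on an abelian group $V$, and that $\beta\colon V\times V\to M$ is biadditive and $Q$-invariant. The formula
\[(v,m)(v',m')=(v+v',\,m+m'+\beta(v,v'))\]
defines a group structure on $V\times M$, and $Q$ acts by automorphisms through the first coordinate. Let $\Gamma$ be the semidirect product. Then $M$ is central in $\Gamma$ and $\Gamma/M=V\rtimes Q$. Writing $v$ for $(v,0)$, we have $[v,v']=\beta(v,v')-\beta(v',v)$.

(1) Let $V$ be free abelian on $(\delta_i)_{i\in\Z}$, and let $Q=\langle t\rangle\cong\Z$ act by $\delta_i\mapsto\delta_{i+1}$. Put $\beta(\delta_i,\delta_j)=e_{j-i-1}$ if $j>i$, and $\beta(\delta_i,\delta_j)=0$ otherwise. This gives Hall's group \cite{Hall}. We have
\[e_n=[\delta_0,\,t^{n+1}\delta_0t^{-n-1}],\]
so $\Gamma$ is generated by $t$ and $\delta_0$, and Theorem \ref{central} applies. Each $\Gamma_R$ is a central extension of $\Z\wr\Z$ with free abelian kernel. It is therefore torsion-free, solvable of derived length at most three, and not virtually cyclic. There are only countably many finitely generated metabelian groups \cite{Hall}, and we discard them.

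(2) Let $Q$ be the first Grigorchuk group, which has intermediate growth \cite{Gr}. It acts on the rooted binary tree, transitively on each level, and the action of the generators on vertices is computable. Let $\Omega\subset\{0,1\}^\N$ be the orbit of $o=111\cdots$, and let $V$ be free abelian on the symbols $\delta_\xi,\delta_\xi'$ with $\xi\in\Omega$. Put $\beta(\delta_\xi,\delta_\zeta')=e_n$ if $\xi\neq\zeta$ and their longest common prefix has length $n$. Let $\beta$ vanish on all other pairs of basis vectors. This form is $Q$-invariant.

By exhaustive search we compute a word $q_n$ in the generators of $Q$ which sends the vertex $1^{n+1}$ to $1^n0$. Then
\[e_n=[\delta_o,\,q_n\delta_o'q_n^{-1}].\]
So $\Gamma$ is generated by $Q$, $\delta_o$ and $\delta_o'$, and Theorem \ref{central} applies. The quotient $\Gamma/M$ is the permutational wreath product $\Z^2\wr_\Omega Q$, which has subexponential growth by Bartholdi and Erschler \cite[Lemma 5.1]{BE}. A finitely generated central extension of a group of subexponential growth has subexponential growth, by Zheng \cite[Lemma 1.1]{Zh}. Hence so does every $\Gamma_R$. As $\Gamma_R$ maps onto $Q$, its growth is intermediate.
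\end{proof}

Groups of intermediate growth with center $\Z^\infty$ were first obtained in \cite{Zh}, also from permutational wreath products. We used the variant above because its central elements are given by explicit words.

\section{Proofs of Theorems \ref{classification} and \ref{commensurated}}
\subsection{Noncomputable seeds}
We say that a finitely generated group $K$ has a \emph{noncomputable seed} if there are an SFT $X$ on $K$ and a symbol $\star$ such that $\{x\in X:x(1_K)=\star\}$ is nonempty and has no computable element. The following is a local form of \cite[Theorem 1.1]{CV}.

\begin{proposition}\label{seed}
If a finitely generated subgroup $K$ of a recursively presented group $G$ has a noncomputable seed, then $G$ does not have the STRP.
\end{proposition}
\begin{proof}
Impose the rules of the SFT on every left coset of $K$. This gives an SFT $X$ on $G$ in which $\star$ appears, and in which no configuration with $\star$ at the identity is computable. The subshifts of $X$ in which $\star$ appears form a nonempty open set.

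Suppose that one of them, say $Y$, is projectively isolated. Then $\Lep(Y)$ is decidable by Theorem \ref{decidable}. Assign $\star$ to the empty word. Go through the other words in order, assigning to each the first symbol which keeps the resulting pattern presentation in $\Lep(Y)$. By compactness this defines a computable element of $Y$ with $\star$ at the identity, a contradiction. Now apply Theorem \ref{doucha}.
\end{proof}

We need a one-dimensional form of Theorem \ref{hanf}. It is close in spirit to the origin-constrained tilings of the hyperbolic plane in \cite{Ro}.

\begin{lemma}\label{sequence}
There are a finite set $D$, an element $d_*\in D$ and a relation $\mathcal R\subset D^4$ such that the set of $d\in D^\N$ satisfying
\[d_0=d_*,\qquad(d_n,d_{n+1},d_{2n},d_{2n+1})\in\mathcal R\quad(n\in\N)\]
is nonempty and has no computable element.
\end{lemma}
\begin{proof}
Let $\nu(i,j)$ be the integer with binary expansion $1^{j+1}0^i$. Give $n$ the type \emph{zero} if $n=0$, \emph{edge} if $n=\nu(0,j)$, \emph{inner} if $n=\nu(i,j)$ with $i\geq1$, and \emph{blank} otherwise. In these four cases the types of $(2n,2n+1)$ are respectively
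\[\text{(zero, edge)},\quad\text{(inner, edge)},\quad\text{(inner, blank)},\quad\text{(blank, blank)}.\]
A letter $d_n$ consists of a type and two elements $\tau_n,\tau_n'\in\Theta$, and $d_*=(\text{zero},\theta_0,\theta_0)$. The relation $\mathcal R$ enforces the above recursion of types and the following conditions.
\begin{itemize}
\item If $n$ has type zero, then $\tau_{2n+1}=\theta_0$.
\item If $n$ has type edge or inner, then $(\tau_n,\tau_{2n})\in\Hor$ and $\tau_{2n}'=\tau_n$.
\item If $n$ has type inner or blank, then $\tau_{n+1}'=\tau_n'$ when $n+1$ is blank, and $(\tau_n',\tau_{n+1})\in\Ver$ when it is not.
\end{itemize}
We have $2\nu(i,j)=\nu(i+1,j)$, and the first non-blank position after $\nu(i+1,j)$ is $\nu(i,j+1)$. So every admissible sequence computes the tiling $(i,j)\mapsto\tau_{\nu(i,j)}$.

Conversely, a tiling $\tau$ gives an admissible sequence. Put $d_0=d_*$, $\tau_{\nu(i,j)}=\tau(i,j)$, and $\tau_n'=\tau(i,j)$ for $\nu(i+1,j)\leq n<\nu(i,j+1)$, and choose the remaining entries arbitrarily.
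\end{proof}

\subsection{Sweeps}
Let $K$ be a finitely generated group, and let $B\leq K$ be a subgroup with a finite symmetric generating set $T$. We regard each left coset of $B$ as a graph, with a directed edge $(g,b)$ from $g$ to $gb$ for every $b\in T$.

\begin{definition}
A sweep of $K$ along $B$ consists of pairwise distinct left cosets $L_0=B,L_1,L_2,\dots$ of $B$, maps $u_n\colon L_n\to L_{n+1}$, functions $\rho_n\colon L_n\to\mathbb R$, and an integer $C\geq2$, with the following properties.
\begin{enumerate}
\item[(S1)] All the elements $g^{-1}u_n(g)$ belong to one finite set $J\subset K$.
\item[(S2)] The numbers $\rho_n(gb)-\rho_n(g)$ and $C\rho_{n+1}(u_n(g))-\rho_n(g)$ are bounded uniformly in $n\in\N$, $g\in L_n$ and $b\in T$.
\item[(S3)] There is a path $1_K=v_0,v_1,v_2,\dots$ in $L_0$ with $\rho_0(v_k)=k$ for all $k$.
\end{enumerate}
\end{definition}

The maps $u_n$ may stretch a path exponentially, and may fold it onto itself any number of times. We overcome this by doing arithmetic in a base larger than the rate of stretching. The encoding of real numbers by bounded increments and carries goes back to Kari \cite{Ka}, and was used on Baumslag--Solitar groups in \cite{AK}. Increments of Lipschitz functions on general groups are used in \cite{Co}.

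\begin{proposition}\label{sweep}
A group which admits a sweep has a noncomputable seed.
\end{proposition}
\begin{proof}
For each element of the finite set $J^{-1}TJ\cap B$ fix a word over $T$ which represents it, and let $\lambda\geq1$ bound the lengths of these words. Take $D,d_*,\mathcal R$ from Lemma \ref{sequence}. Choose an integer $q>\max(C\lambda,|D|)$, and identify $D$ with a subset of $\{0,\dots,q-2\}$. Below, $i$ ranges over $\{0,1,2\}$. It is an exponent in $q^i$ and an index elsewhere.

\emph{The intended configuration.}
Fix a sequence $d$ as in Lemma \ref{sequence}, and put
\[e_n^0=0,\qquad e_n^1=d_n,\qquad e_n^2=qd_{2n}+d_{2n+1},\]
\[\alpha_n^0=1,\qquad\alpha_n^1=\sum_{k\geq0}d_{n+k}\,q^{-k-1},\qquad\alpha_n^2=\alpha_{2n}^1.\]
Then $\alpha_n^i\in[0,1]$, $\alpha_0^1=\alpha_0^2$, and $\alpha_{n+1}^i=q^i\alpha_n^i-e_n^i$. For $g\in L_n$ and $b\in T$ define $f^i(g)=\lfloor\alpha_n^i\rho_n(g)\rfloor$ and
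\[\Delta^i(g,b)=f^i(gb)-f^i(g),\qquad c^i(g)=Cf^i(u_n(g))-q^if^i(g)+e_n^if^0(g).\]
Up to a bounded rounding error, $c^i(g)$ equals $\alpha_{n+1}^i\bigl(C\rho_{n+1}(u_n(g))-\rho_n(g)\bigr)$. So by (S2) the integers $\Delta^i(g,b)$ and $c^i(g)$ are uniformly bounded.

At each $g\in L_n$ we write an \emph{active} symbol, which records:
\begin{itemize}
\item the element $j(g)=g^{-1}u_n(g)\in J$;
\item the quadruple $(d_n,d_{n+1},d_{2n},d_{2n+1})\in\mathcal R$;
\item the integers $c^i(g)$ and $\Delta^i(g,b)$ for $b\in T$;
\item a \emph{base} mark if $n=0$, and a \emph{ray} mark if $g$ is one of the $v_k$.
\end{itemize}
At all other elements we write a blank symbol. Only finitely many symbols are used, and we take them as our alphabet. Let $\star$ be the symbol at $1_K$.

\emph{The rules.}
Consider any configuration over this alphabet. For an active $g$ with quadruple $(x_1,x_2,x_3,x_4)$, put $u(g)=gj(g)$, $e^0(g)=0$, $e^1(g)=x_1$ and $e^2(g)=qx_3+x_4$. For a path $\gamma$ of active elements, let $\Delta^i(\gamma)$ be the sum of $\Delta^i$ over its edges. Let $X$ be the SFT defined by the following rules, for every active $g$ and every $b\in T$.
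\begin{enumerate}
\item[(R1)] The element $gb$ is active, it has the same quadruple as $g$, and it has a base mark if $g$ does. Moreover $j(g)^{-1}b\,j(gb)\in B$.
\item[(R2)] The element $u(g)$ is active, and the first entry of its quadruple is the second entry of the quadruple of $g$.
\item[(R3)] Let $\gamma(g,b)$ be the path from $u(g)$ to $u(gb)$ spelled by the fixed word for $j(g)^{-1}b\,j(gb)$. Then, for each $i$,
\[C\Delta^i(\gamma(g,b))-q^i\Delta^i(g,b)+e^i(g)\Delta^0(g,b)=c^i(gb)-c^i(g).\]
\item[(R4)] If $g$ has a base mark, then $\Delta^1(g,b)=\Delta^2(g,b)$.
\item[(R5)] If $g$ has a ray mark, there is $b'\in T$ such that $gb'$ has a ray mark and $\Delta^0(g,b')=1$.
\end{enumerate}
The intended configuration satisfies these rules.

\emph{No seeded configuration is computable.}
Let $x\in X$ be arbitrary with $x(1_K)=\star$. From now on all notation refers to $x$. Put $g_n=u^n(1_K)$. By (R1) and (R2), there are $d,d'\in D^\N$ with $d_0=d_*$ such that every element of $g_nB$ is active with quadruple
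\[(d_n,d_{n+1},d_{2n}',d_{2n+1}')\in\mathcal R.\]
The sequence $d$ is computable from $x$. By Lemma \ref{sequence}, it suffices to prove that $d=d'$.

Fix $N\geq1$. By (R5) and (R4), there is a path $\gamma_0$ with $N$ edges, starting at $1_K$, such that $\Delta^0(\gamma_0)=N$ and $\Delta^1(\gamma_0)=\Delta^2(\gamma_0)$. Obtain $\gamma_{n+1}$ from $\gamma_n$ by replacing each edge $(g,b)$ with $\gamma(g,b)$. Then $\gamma_n$ is a path in $g_nB$ with at most $\lambda^nN$ edges. Put $F_n^i=C^n\Delta^i(\gamma_n)$.

In the following estimates the implied constants depend neither on $n$ nor on $N$. When we sum (R3) along $\gamma_n$ the right-hand side telescopes, so
\[F_{n+1}^i=q^iF_n^i-e^i(g_n)F_n^0+O(C^n).\]
For $i=0$ this gives $F_n^0=N+O(C^n)$, since $C\geq2$. Hence for $i=1,2$ we have
\[q^{-in}F_n^i-q^{-i(n+1)}F_{n+1}^i=Ne^i(g_n)\,q^{-i(n+1)}+O\bigl((C/q)^n\bigr).\]
Also $F_n^i=O(N(C\lambda)^n)$, so for fixed $N$ the numbers $q^{-in}F_n^i$ tend to $0$. Summing over $n$ gives
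\[F_0^1=N\sum_{n\geq0}d_n\,q^{-n-1}+O(1),\qquad F_0^2=N\sum_{n\geq0}d_n'\,q^{-n-1}+O(1).\]
Since $F_0^1=F_0^2$ and $N$ is arbitrary, the two series have the same value. Expansions in base $q$ which avoid the digit $q-1$ are unique, so $d=d'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{commensurated}]
Let $B\leq K$ be the commensurated subgroup, and let $S$ be a finite symmetric generating set of $K$. By Propositions \ref{seed} and \ref{sweep}, it suffices to construct a sweep along $B$.

For $s\in S$ write $B=(B\cap sBs^{-1})P_s$ with $P_s$ finite, and let $J=\bigcup_sP_s^{-1}s$. For all $g\in K$, $s\in S$ and $h\in gB$, there is then $j\in J$ with $hj\in gsB$. Hence the graph on $K/B$ joining each $gB$ to $gsB$ is locally finite. It is infinite and connected, so it contains an infinite path $L_0=B,L_1,\dots$ without repetitions. Choose maps $u_n\colon L_n\to L_{n+1}$ and $\bar u_n\colon L_{n+1}\to L_n$ which multiply each point on the right by some element of $J$.

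The sets $J^{-1}TJ\cap B$ and $JJ\cap B$ are finite. So there is an integer $C\geq2$ such that, in the graph metrics of the cosets, each $\bar u_n$ is $C$-Lipschitz and each $\bar u_n\circ u_n$ moves points by at most $C$. Let $\rho_0$ be the word length on $B$, and put $\rho_{n+1}=C^{-1}\rho_n\circ\bar u_n$. Every $\rho_n$ is $1$-Lipschitz, and
\[|C\rho_{n+1}(u_n(g))-\rho_n(g)|=|\rho_n(\bar u_n(u_n(g)))-\rho_n(g)|\leq C.\]
This proves (S1) and (S2). A geodesic ray in the infinite group $B$ gives (S3).
\end{proof}

\subsection{The classification}
We need three more lemmas.

\begin{lemma}\label{character}
Let $B$ be an infinite finitely generated elementary amenable group, and let $\varphi$ be an injective endomorphism of $B$. There is a subgroup $B_0$ of finite index with $\varphi(B_0)\subset B_0$, such that the linear map $\chi\mapsto\chi\circ\varphi$ on $\operatorname{Hom}(B_0,\Q)$ is not nilpotent. In particular $\operatorname{Hom}(B_0,\Q)\neq0$.
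\end{lemma}
\begin{proof}
We use the hierarchy of \cite[\S3]{KLM}. The class $\mathcal X_0$ consists of the trivial group. A group belongs to $\mathcal X_{\alpha+1}$ if it has a normal subgroup whose finitely generated subgroups lie in $\mathcal X_\alpha$, with finitely generated virtually abelian quotient. At limit ordinals one takes unions. Each $\mathcal X_\alpha$ is closed under subgroups, and their union is the class of elementary amenable groups.

Consider the least ordinal whose class contains a subgroup $B_1$ of finite index in $B$. It is neither zero nor a limit, so we write it as $\alpha+1$. After shrinking $B_1$, there is a normal subgroup $N$ of $B_1$ such that $B_1/N$ is free abelian and all finitely generated subgroups of $N$ lie in $\mathcal X_\alpha$. Let $B_0$ be the intersection of all subgroups of $B$ of index at most $[B:B_1]$. It has finite index, and $\varphi(B_0)\subset B_0\subset B_1$.

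If the linear map were nilpotent, some $\varphi^n(B_0)$ would be killed by every homomorphism $B_0\to\Q$, and so would lie in $N$. Then $B_0\cong\varphi^n(B_0)$ would belong to $\mathcal X_\alpha$, contrary to minimality.
\end{proof}

Bartholdi and Salo \cite{BaS} simulate a seeded grid on the lamplighter group. We include a direct argument covering all the cases we need.

\begin{lemma}\label{lamplighter}
For every prime $p$, the group $(\Z/p\Z)\wr\Z$ has a noncomputable seed.
\end{lemma}
\begin{proof}
Let $a$ and $t$ be the standard generators, so that the elements $a_k=t^kat^{-k}$ commute. For $i\leq j$ put $m_{i,j}=a_ia_{i+1}\cdots a_j$. The cosets $m_{i,j}\langle t\rangle$ are pairwise distinct, and
\[t^ia=m_{i,i}t^i,\qquad(m_{i,j}t^j)\,ta=m_{i,j+1}t^{j+1},\qquad(m_{i,j}t^i)\,t^{-1}a=m_{i-1,j}t^{i-1}.\]
The symbol at $g$ consists of a label $\ell(g)$, which is blank or belongs to $\Theta$, and a set of marks. We require $\ell(gt)=\ell(g)$ and the following.
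\begin{itemize}
\item If $g$ is marked \emph{origin}, then it is marked \emph{base} and $\ell(ga)=\theta_0$.
\item If $g$ is marked \emph{base}, then so are $gt^{\pm1}$, and $ga$ is marked \emph{left} and \emph{right}.
\item If $g$ is marked \emph{right}, then so is $gta$, and $(\ell(g),\ell(gta))\in\Hor$ unless $\ell(g)$ is blank.
\item If $g$ is marked \emph{left}, then so is $gt^{-1}a$, and $(\ell(g),\ell(gt^{-1}a))\in\Ver$ unless $\ell(g)$ is blank.
\end{itemize}
Let $\star$ have blank label and the marks origin and base. If $\star$ is at the identity, the rules force the mark base on $\langle t\rangle$, the mark right at every $m_{i,j}t^j$, and the mark left at every $m_{i,j}t^i$. So $(j,k)\mapsto\ell(m_{-k,j})$ is a tiling, and the configuration is not computable.

Conversely, take a tiling $\tau$. Use only the marks just listed, give the coset $m_{-k,j}\langle t\rangle$ the label $\tau(j,k)$ for $j,k\geq0$, and leave all other labels blank. All rules are then satisfied.
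\end{proof}

The last lemma is a routine extension of the cases of $\Z$ and of the infinite dihedral group \cite{KR,Do}.

\begin{lemma}\label{cyclic}
Every virtually cyclic group has the STRP.
\end{lemma}
\begin{proof}
We apply Theorem \ref{doucha}. If $G$ is finite, then $S(\A^G)$ is discrete. Otherwise, take an infinite normal subgroup $\langle t\rangle$ with a finite transversal $P$. Identify $x\in\A^G$ with the sequence $n\mapsto(x(t^nf))_{f\in P}$ over $\A^P$.

Every nonempty basic open set has the form $\{X:\Lep_k(X)=\Lep_k(Z)\}$ with $Z$ an SFT on $G$. Then $Z$ is also an SFT on $\Z$, so each element of $\Lep_k(Z)$ appears in a point of $Z$ which is eventually periodic in both directions. Choose one such point for each element. The closure of the union of their $G$-orbits consists of finitely many $\langle t\rangle$-orbits, all eventually periodic in both directions. It contains a $k$-minimal subshift $X$ with $\Lep_k(X)=\Lep_k(Z)$.

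As a subshift on $\Z$, the set $X$ consists of finitely many such orbits, so it is sofic. Write it as the image of an SFT $Y\subset\B^\Z$ under a map of letters $\pi\colon\B\to\A^P$. Consider the pairs $(x,y)\in\A^G\times\B^G$ such that $(y(gt^n))_n\in Y$ and $\pi(y(g))=(x(gf))_{f\in P}$ for all $g$. They form an SFT on $G$. Its projection is $X$, since $y$ can be chosen separately on each coset of $\langle t\rangle$. By Lemma \ref{isolation}, $X$ is projectively isolated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
By Lemma \ref{cyclic} we may assume that $G$ is not virtually cyclic. In all three cases $G$ is recursively presented. In case (3) this holds because finitely generated metabelian groups are finitely presented relative to the metabelian law \cite{Hall}.

(1) By Lemma \ref{character} applied to the identity map, a subgroup $K$ of finite index in $G$ maps onto $\Z$. The group $K$ is finitely presented and has no nonabelian free subgroup. By the theorem of Bieri and Strebel \cite{BSt}, it is an ascending HNN extension of a finitely generated subgroup of the kernel. That is, $K=\langle B,t\rangle$, where $B$ is a finitely generated subgroup of the kernel, $t$ maps to a generator of $\Z$, and $\varphi(b)=t^{-1}bt$ maps $B$ into itself. The group $B$ is infinite, as $K$ is not virtually cyclic.

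Replace $B$ with the subgroup given by Lemma \ref{character}. The map $\chi\mapsto\chi\circ\varphi$ restricts to an automorphism $\Phi$ of a nonzero subspace of the finite-dimensional space $\operatorname{Hom}(B,\Q)$. Choose $\chi_0$ in this subspace and $b_0\in B$ with $\chi_0(b_0)=1$, and include $b_0$ in the generating set $T$ of $B$. The homomorphisms $\chi_n=\Phi^{-n}\chi_0$ satisfy $\chi_{n+1}\circ\varphi=\chi_n$, and $\max_{b\in T}|\chi_n(b)|=O(C^n)$ for some integer $C\geq2$. Put
\[L_n=t^nB,\qquad u_n(g)=gt,\qquad\rho_n(t^nb)=C^{-n}\chi_n(b),\qquad v_k=b_0^k.\]
Since $u_n(t^nb)=t^{n+1}\varphi(b)$, we have $C\rho_{n+1}\circ u_n=\rho_n$. So these data form a sweep, and Propositions \ref{sweep} and \ref{seed} apply.

(2) More generally, suppose that $G$ has an abelian normal subgroup $A$ containing an element $a$ of infinite order. In case (2), the last nontrivial term of the derived series is such a subgroup. If $A$ contains $\Z^2$, apply Theorem \ref{commensurated} with $K=\Z^2$. Otherwise $\langle a\rangle$ meets each of its conjugates nontrivially, so it is commensurated in $G$. It has infinite index, and Theorem \ref{commensurated} applies with $K=G$.

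(3) If the commutator subgroup $G'$ is finite, then the center of $G$ has finite index. By the argument for (2), we may therefore assume that $G'$ is an infinite torsion group. It is a Noetherian $\Z[G/G']$-module \cite{Hall}, so it has finite exponent. Hence for some prime $p$ the submodule $A=\{a\in G':a^p=1\}$ is infinite.

The module $A$ is finitely generated over $\mathbb F_p[t_1^{\pm1},\dots,t_r^{\pm1}]$, where $t_1,\dots,t_r$ generate $G$. If each of its generators were annihilated by a nonzero polynomial in each single variable $t_i$, then $A$ would be finite. So there are $a\in A$ and $t\in G$ such that the conjugates $t^kat^{-k}$, $k\in\Z$, are linearly independent over $\mathbb F_p$. Then $\langle a,t\rangle\cong(\Z/p\Z)\wr\Z$, and we conclude by Lemma \ref{lamplighter} and Proposition \ref{seed}.
\end{proof}

\section{Further remarks and questions}
The groups constructed for Theorem \ref{main} contain $\Z^2$, so they have noncomputable seeds and cannot be recursively presented. For the same reason they carry SFTs of nonzero Medvedev degree \cite{My}. The recursive presentation in \cite[Theorem 1.1]{CV} is therefore a necessary hypothesis, even for solvable groups. Since Hall's groups have $\Z\wr\Z$ as their quotient by the center, we also see that the STRP does not pass to central quotients.

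Theorem \ref{central} applies to the direct product of Hall's group with any finitely generated group. It follows that every finitely generated amenable group embeds in an amenable group with the STRP, and likewise for solvable groups. It also follows that the question on direct products in \cite[\S4]{CV} has a negative answer among solvable groups.

Our results do not decide whether an amenable example can have a recursive presentation. Such an example would have no noncomputable seed.

\begin{question}
Is every recursively presented amenable group with the STRP virtually cyclic?
\end{question}

The proof of Theorem \ref{classification}(1) depends on homomorphisms to $\Z$. Proposition \ref{seed} reduces the negative part of the classification of all finitely presented groups to the following problem.

\begin{question}
Does every finitely presented group which is not virtually free have a noncomputable seed?
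\end{question}

\end{document}
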